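\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\an}{{\rm an}}

\title[Local systems without companions]{Local systems without companions on curves over local fields}
\author{Claude}
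\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Deligne's companion conjecture, a theorem for smooth varieties over finite fields, becomes false over local fields. Over every local field of odd residue characteristic $p$ we construct, on the projective line minus five points, a compatible system of geometrically irreducible $\ell$-adic local systems of rank $2$ which cannot be extended to any prime in a prescribed finite set of odd primes different from $p$. All its stalks are Tate modules of elliptic curves. There are also counterexamples in every higher rank, and on projective curves. The obstruction is one of integrality: a lattice in a companion would force the ratio of the thicknesses of two nodes to be an $\ell$-adic unit.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $K$ be a non-archimedean local field with ring of integers $\sO_K$, uniformizer $\pi$ and residue field $k$ of characteristic $p$. Let $X$ be a smooth geometrically connected curve over $K$, and $\ell,\ell'$ be primes different from $p$. The residue field $K(x)$ of a closed point $x\in X$ is a local field, with Weil group $W_x$. The {\it Weil traces} of a lisse $\bar\Q_\ell$-sheaf $\sV$ on $X$ are the numbers ${\rm tr}(w\,|\,\sV_x)$, for all $x$ and all $w\in W_x$. Given a field isomorphism $\iota:\bar\Q_\ell\to\bar\Q_{\ell'}$, an {\it $\iota$-companion} of $\sV$ is a lisse $\bar\Q_{\ell'}$-sheaf on $X$ whose Weil traces are the images under $\iota$ of those of $\sV$. This is the usual notion of compatibility over a local field, see \cite{Zhe09}.

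Over a finite field, Deligne conjectured that irreducible lisse sheaves with finite determinant have companions \cite[Conj.~1.2.10]{Del80}. This was proved by L.~Lafforgue on curves \cite[Thm.~VII.6]{Laf02} and by Drinfeld on smooth varieties \cite[Thm.~1.1]{Dri12}. The analogous question over $K$ is whether {\it every geometrically irreducible lisse sheaf with finite determinant on $X$ has $\iota$-companions}. It is not part of Deligne's conjecture, and to our knowledge it has not been answered.

Several facts speak for a positive answer. If $X$ has a smooth projective model over $\sO_K$ to which $\sV$ extends, then companions exist by Lafforgue's theorem applied to the special fibre. Compatibility over $K$ is preserved by the six operations \cite{Zhe09}. For $\ell=p$, geometric irreducibility alone forces a local system over a $p$-adic field to be de Rham up to a twist \cite{Pet23}. Nevertheless the answer is negative. We prove:

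\begin{thm}\label{thm:main}
Assume that $p$ is odd. Let $n\ge 1$ be an integer and
$$X=\P^1_K\setminus\{0,\ 16\pi,\ 1,\ 1+16\pi^n,\ \infty\}.$$
One can attach to every closed point $x\in X$ an elliptic curve $E_x$ over $K(x)$ so that the following holds for every odd prime $\ell\ne p$.
\begin{itemize}
\item[1)] If $\ell\nmid n$, there is a lisse $\bar\Q_\ell$-sheaf $\sV_\ell$ of rank $2$ on $X$ whose stalk at every $x$ is isomorphic to $V_\ell(E_x)\otimes\bar\Q_\ell$. Its determinant is $\bar\Q_\ell(1)$ and its geometric monodromy is Zariski dense in $SL(2)$.
\item[2)] If $\ell\mid n$ and $2\le r\le\ell$, no lisse $\bar\Q_\ell$-sheaf on $X$ has at every $x$ the Weil traces of $\Sym^{r-1}V_\ell(E_x)$. This remains so after any finite extension of $K$.
\end{itemize}
\end{thm}

The Weil traces of $V_\ell(E_x)$ are rational and independent of $\ell$. Let $\ell,\ell'$ be distinct odd primes different from $p$, let $2\le r\le\ell'$, and take $n=\ell'$. Then $(\Sym^{r-1}\sV_\ell)(\frac{1-r}{2})$ is geometrically irreducible of rank $r$ with trivial determinant, and it has no $\iota$-companion for any $\iota$. So the answer is negative in every rank $r\ge2$. In rank $1$ it is trivially positive. The punctures can be avoided:

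\begin{thm}\label{thm:proj}
Assume that $p$ is odd and that $-1$ is a square in $K$. For every $n\ge1$ there is a smooth projective geometrically connected curve $X$ over $K$ for which the conclusion of Theorem~\ref{thm:main} holds.
\end{thm}

The sheaves are constructed by analytic patching, a method going back to Harbater \cite{Har87}. Their closest relatives known to us are the non-integral rational variations of Hodge structure on complex curves of Baldi--Lam \cite{BL26} and Hu--Zuo \cite{HZ26}. The lattice carried by a companion is used to prove integrality statements in \cite{EG18}. Lemma~\ref{lem:density} below is a variant of the density arguments of Vidal \cite{Vid04} and Lu--Zheng \cite{LZ19}.

We sketch the proof of Theorem~\ref{thm:main}. The stable reduction of $X$ is a chain of three projective lines, with nodes of thickness $1$ and $n$. Over each outer line we put a Legendre family, and over the middle line a family of Tate curves. The Tate modules can be glued across the nodes after rescaling one extension class by $n$. This preserves the lattices when $\ell\nmid n$.

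For $\ell\mid n$ it is not enough to observe that this particular gluing fails, because Weil traces do not determine a sheaf. On a Mumford curve, for instance, every sheaf coming from the Schottky group has the Weil traces of a constant sheaf. So we start from an arbitrary sheaf with the prescribed traces, which is not assumed to be irreducible or tame, and choose a lattice in it. The traces determine the semisimplification at the generic point of each line. On the outer lines they even determine the lattice, as the Legendre family is irreducible modulo $\ell$. We then consider the smallest ideal modulo which the inertia group of the middle line acts trivially. By Abhyankar's lemma it can be computed at either node. One node gives $(1)$ and the other gives $(n)$.

\section{Lisse sheaves with prescribed elliptic stalks on the punctured projective line}\label{sec:glue}

In this section we construct the sheaves $\sV_\ell$. From now on $p$ is odd, $\ell\neq p$ is an odd prime, and $\fo$ is the ring of integers of a finite extension of $\Q_\ell$. We normalize the valuation $v$ by $v(\pi)=1$. Analytic spaces are those of \cite{Ber90}. A lisse $\fo$-sheaf on such a space is a compatible system of finite locally constant \'etale sheaves of free $\fo/\ell^j$-modules. These sheaves glue along open coverings. On an affinoid with algebra $\sA$ they are the same as lisse $\fo$-sheaves on $\Spec(\sA)$.

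By Kummer theory, an invertible function $f$ on a $K$-analytic space defines a class $[f]\in{\rm Ext}^1(\fo,\fo(1))$, and $[fg]=[f]+[g]$. For an $\fo$-linear combination $\kappa=\sum c_j[f_j]$ we denote the corresponding extension by
$$0\to\fo(1)\to\sK(\kappa)\to\fo\to0.$$
If $|f|<1$, then $\sK([f])$ is the Tate module of $\G_m/f^{\Z}$, tensored with $\fo$.

\begin{lemma}\label{lem:kummer}
\begin{itemize}
\item[1)] If $f=-1$, or if $|f-1|<1$ at every point, then $[f]=0$.
\item[2)] If $c\in\fo^\times$, then $\sK(\kappa)\cong\sK(c\kappa)$. If $c$ is a square, the isomorphism can be chosen to induce the identity on the determinant $\fo(1)$.
\item[3)] Let $x$ be a point with $K(x)$ finite over $K$, and put $\nu(x)=\sum c_jv(f_j(x))$. If $\nu(x)\neq0$, then $\sK(\kappa)_x\otimes\bar\Q_\ell\cong V_\ell(E)\otimes\bar\Q_\ell$ for every Tate curve $E$ over $K(x)$. If $\nu(x)=0$, this stalk is $\bar\Q_\ell(1)\oplus\bar\Q_\ell$.
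\end{itemize}
\end{lemma}

\begin{proof}
In 1), $f$ has a compatible system of $\ell^j$-th roots, given by $-1$ or by the binomial series. In 2), push-out along $c$ gives an isomorphism which is $c$ on $\fo(1)$ and $1$ on $\fo$. If $c=\gamma^2$, we divide it by $\gamma$. For 3), the valuation identifies $H^1(K(x),\Q_\ell(1))$ with $\Q_\ell$, since $\ell\ne p$. Hence the stalk splits exactly when $\nu(x)=0$, and all non-split extensions have isomorphic middle terms.
\end{proof}

We use the following constant twist of the Legendre family,
$$\sE_\lambda:\quad \eta^2=\xi(\xi+1)(\xi+\lambda).$$
It is an elliptic curve over $\sO_K[\lambda,1/\lambda(1-\lambda)]$. We fix $m\in\{1,2\}$. The case $m=2$ is needed only for Theorem~\ref{thm:proj}.

\begin{lemma}\label{lem:legendre}
\begin{itemize}
\item[1)] On the punctured disc $0<|\lambda|<1$ one has $T_\ell(\sE_\lambda)\cong\sK(2[\lambda/16])$. Over $k((\lambda))$, the curve $\sE_\lambda$ is a Tate curve whose parameter has valuation $2$.
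\item[2)] Put $\lambda=16/u^m$. The absolute Galois group of $\bar k(u)$ has image $SL(2,\F_\ell)$ on $\sE_\lambda[\ell]$. Its image on $V_\ell(\sE_\lambda)$ is Zariski dense in $SL(2)$.
\end{itemize}
\end{lemma}

\begin{proof}
At $\lambda=0$ the cubic has a node with rational tangents, and
$$1/j=\lambda^2(1-\lambda)^2/256(1-\lambda+\lambda^2)^3.$$
So over $\Z[\frac12]((\lambda))$ it is the Tate curve with a parameter in $(\lambda/16)^2(1+\lambda\Z[\frac12][[\lambda]])$, see \cite[VII]{DR73}. With Lemma~\ref{lem:kummer}, 1) this proves 1).

By Igusa's theorem \cite{Igu59}, the geometric monodromy of the Legendre family on its $\ell$-torsion is $SL(2,\F_\ell)$ in every characteristic prime to $2\ell$. This group is generated by elements of order $\ell$, so it has no subgroup of index $2$, and the image does not shrink over $\bar k(u)$. The Zariski closure of the $\ell$-adic image is then an irreducible subgroup of $SL(2)$. By 1) it contains a non-trivial unipotent element, so it is $SL(2)$.
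\end{proof}

Let $z$ be the coordinate on $\P^1_K$. Put $a_0=1$, $a_1=n$, and for $i=0,1$
$$u_i=(z-i)/\pi^{a_i},\qquad \lambda_i=16/u_i^m.$$
Let $C=\{0,16\}$ if $m=1$, and $C=\{0,4,-4\}$ if $m=2$. The elements of $C$ are distinct modulo $\pi$. We define $X_m$ as the complement in $\P^1_K$ of $\infty$ and of the points $u_i=c$, for $i=0,1$ and $c\in C$. Thus $X_1$ is the curve of Theorem~\ref{thm:main}. The space $X_m^{\an}$ is covered by its open subsets
$$U_i=\{|z-i|<1\}\quad(i=0,1),\qquad \Omega=\{|u_0|>1,\ |u_1|>1\}.$$
Here $U_0\cap U_1$ is empty, and $U_i\cap\Omega$ is the open annulus
$$A_i=\{|\pi|^{a_i}<|z-i|<1\}.$$
For a closed point $x\in U_i$ we put $E_x=\sE_{\lambda_i(x)}$. For every other closed point we put $E_x=\G_m/\pi^{\Z}$.

\begin{proposition}\label{prop:exist}
If $\ell\nmid n$, there is a lisse $\Z_\ell$-sheaf $\sT_\ell$ on $X_m$ such that $\sV_\ell=\sT_\ell\otimes\bar\Q_\ell$ has the properties listed in Theorem~\ref{thm:main}, 1).
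\end{proposition}

\begin{proof}
On $U_i$ we take $T_\ell(\sE_{\lambda_i})$. By Lemma~\ref{lem:legendre}, its restriction to $A_i$ is $\sK(\kappa_i)$, where $\kappa_i=2m(a_i[\pi]-[z-i])$. On $\Omega$ we take $\sK(\kappa)$, where
\begin{equation}\label{eq:kappa}
\kappa=2m\big(n[\pi]-n[z]-[z-1]\big).
\end{equation}
By Lemma~\ref{lem:kummer}, 1), we have $[z-1]=0$ on $A_0$ and $[z]=0$ on $A_1$. Hence
$$\kappa|_{A_0}=n\kappa_0,\qquad\kappa|_{A_1}=\kappa_1.$$
As $n\in\Z_\ell^\times$, Lemma~\ref{lem:kummer}, 2) allows us to glue the three sheaves to a lisse $\Z_\ell$-sheaf on $X_m^{\an}$.

Each of the three sheaves is the restriction of an algebraic lisse sheaf on an open subset of $\P^1_K$. So its torsor of bases modulo $\ell^j$ extends by normalization to a finite covering across the punctures. After gluing we obtain a tower of finite coverings of $\P^{1,\an}_K$, with compatible actions of the groups $GL(2,\Z/\ell^j)$. By GAGA \cite[\S3.4]{Ber90} this tower is algebraic. It defines $\sT_\ell$.

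The stalks on $U_i$ are the required ones. At a closed point outside $U_0\cup U_1$ we have $v(z)=v(z-1)\le0$, so $\nu(x)\ge2mn>0$ and Lemma~\ref{lem:kummer}, 3) applies. The sheaf $\det(\sT_\ell)(-1)$ is constant on $U_0$, $U_1$ and $\Omega$. As the $A_i$ are connected and $U_0\cap U_1$ is empty, it is constant. Finally, consider the completion of $K(u_0)$ for the Gauss norm. Over this field $\sT_\ell$ is the Tate module of $\sE_{\lambda_0}$, which has good reduction. So the geometric monodromy group of $\sT_\ell$ contains that of $\sE_{\lambda_0}$ over $\bar k(u_0)$, and Lemma~\ref{lem:legendre}, 2) gives the density.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We write $G_F$ for the absolute Galois group of a field $F$. If $F$ is complete and discretely valued, $I_F\subset G_F$ denotes the inertia group. We first pass from closed points to the generic point of the special fibre.

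\begin{lemma}\label{lem:density}
Let $P\in\sO_K[u]$ be monic, $R$ be the $\pi$-adic completion of $\sO_K[u,1/P]$, and $F$ be the completion of $K(u)$ for the Gauss norm. If two lisse $\bar\Q_\ell$-sheaves on $\Spec(R[1/\pi])$ have the same Weil traces at all closed points, then their characters agree on $G_F$.
\end{lemma}

\begin{proof}
Fix an element of $G_F$. Let $S$ be a connected finite \'etale Galois $R[1/\pi]$-algebra with group $G$, and let $g\in G$ be the image of our element. Characters are continuous class functions. So it suffices to find a closed point $x$ and an element of $W_x$ whose image in $G$ is conjugate to $g$. In doing so we may enlarge $S$.

Let $K'$ be the algebraic closure of $K$ in $S$, let $k'$ be its residue field, and let $S^\circ$ be the integral closure of $R$ in $S$. The reduced fibre theorem \cite[Thm.~1.3]{BLR95} says that, after a finite extension of the ground field, the ring of power bounded elements of a geometrically reduced affinoid algebra has geometrically reduced special fibre. A purely inseparable extension of $K$ changes none of the groups involved. So after enlarging $S$ by a Galois extension of the constants, we may assume that the curve $\Spec(S^\circ\otimes_{\sO_{K'}}k')$ is reduced, with geometrically irreducible components. As $g$ comes from $G_F$, it stabilizes one of these components, say $Z$.

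Put $N=|G|$. Choose $w$ in the Weil group of $K$ which agrees with $g$ on $K'$ and acts on $\bar k$ as the $d$-th power of Frobenius, with $d>0$. We may take $d$ as large as we like. Let $K''$ be the compositum of $K'$ with the unramified extension of $K$ of degree $dN$. Its residue field has degree $dN$ over $k$, because $[k':k]$ divides $N$. The element $w$ has order $N$ both on $K''$ and on its residue field. So $K''$ is unramified of degree $N$ over the fixed field $L$ of $w$, and the residue field $k_L$ of $L$ has degree $d$ over $k$.

The automorphism $g\otimes w$ of $S^\circ\otimes_{\sO_{K'}}\sO_{K''}$ is a descent datum for the \'etale extension $\sO_{K''}/\sO_L$. Its invariants form a flat $\pi$-adically complete $\sO_L$-algebra $S_L$. The special fibre of $S_L$ is a curve over $k_L$ which over $\bar k$ does not depend on $d$, and $Z$ descends to a geometrically irreducible component of it. By the Weil bound, this curve has a smooth $k_L$-point when $d$ is large. By Hensel's lemma the point lifts to $S_L\to\sO_L$. Extending scalars, we obtain a homomorphism $\varphi:S\to K''$ with
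$$\varphi\circ g=w\circ\varphi.$$
Its restriction to $R[1/\pi]$ takes values in $L$ and defines a closed point $x$. Then $w\in W_x$, and the displayed relation says that $w$ maps to the conjugacy class of $g$.
\end{proof}

Next we compare the two branches of a node. The ring
$$B^\circ=\sO_K[[s,t]]/(st-\pi)$$
is regular local with parameters $s,t$, and $B=B^\circ[1/\pi]$ is the ring of bounded analytic functions on the annulus $|\pi|<|s|<1$. Let $F_s$ and $F_t$ be the completions of its fraction field for the $s$-adic and the $t$-adic valuation. Both have $\pi$ as a uniformizer. Their residue fields are $k((t))$ and $k((s))$ respectively. Let $J\subset G_{F_s}$ be the inverse image of $I_{k((t))}$.

\begin{lemma}\label{lem:node}
Let $\Lambda$ be a lisse $\fo$-sheaf on $\Spec(B)$ which is unramified over $F_s$ and tame over $F_t$. Then $J$ and $I_{F_t}$ have conjugate images in $GL(\Lambda)$.
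\end{lemma}

\begin{proof}
Let $B^{\rm sh}$ be the strict henselization of $B^\circ$. Both groups fix the maximal unramified extension of $K$, so they map to the fundamental group of $\Spec(B^{\rm sh}[1/st])$. By Abhyankar's lemma \cite[XIII, Cor.~5.3]{SGA1}, the tame quotient of this group is $\hat\Z^{(p')}(1)\times\hat\Z^{(p')}(1)$. The factors act on the roots of $s$ and of $t$ of order prime to $p$, and they are the inertia groups along $s=0$ and $t=0$. By assumption the action on $\Lambda$ factors through the projection to the second factor. Now $t$ is a uniformizer of $F_t$, and its residue in $k((t))$ is a uniformizer of that field. Hence both $I_{F_t}$ and $J$ map onto the second factor.
\end{proof}

We return to the notation of Section~\ref{sec:glue}. Let $M\subset X_m^{\an}$ be the affinoid obtained from $\P^{1,\an}_K$ by removing the open discs
\begin{equation}\label{eq:discs}
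\{|z|>1\},\qquad\{|u_i-c|<1\}\quad(i=0,1,\ c\in C).
\end{equation}
There is one disc around each puncture. The space $M$ contains the annuli $A_i$ and the affinoids
$$Y=\{|z|=|z-1|=1\},\qquad Y_i=\{|u_i-c|=1\text{ for all }c\in C\}.$$
The algebras of $Y$ and $Y_i$ are of the form considered in Lemma~\ref{lem:density}.

\begin{proposition}\label{prop:obstruction}
Let $2\le r\le\ell$, let $K'/K$ be a finite extension, and let $\sA$ be the algebra of $M_{K'}$. Suppose that a lisse $\bar\Q_\ell$-sheaf $\sW$ on $\Spec(\sA)$ has at every closed point the Weil traces of $\Sym^{r-1}V_\ell(E_x)$. Then $\ell\nmid n$.
\end{proposition}

\begin{proof}
Let $\pi'$ be a uniformizer of $K'$, let $k'$ be its residue field, and let $e$ be the ramification index of $K'/K$. Put $b_i=ea_i$. We apply the two lemmas with $K'$ in place of $K$.

For a suitable $\fo$, the sheaf $\sW$ comes from a lisse $\fo$-sheaf $\Lambda$. If a group $H$ acts on the fibre of $\Lambda$, we denote by $\fc(H)\subset\fo$ the ideal generated by the matrix entries of all $g-1$, $g\in H$. It does not depend on the basis. Let $F$ and $F_i$ be the completions of $K'(z)$ for the Gauss norms in $z$ and in $u_i$. We compute $\fc(I_F)$ in two ways.

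On $Y$ the curves $E_x$ are Tate curves, so $\sW$ has the Weil traces of $\bigoplus_{j=0}^{r-1}\bar\Q_\ell(j)$. By Lemma~\ref{lem:density}, this sum is the semisimplification of $\sW$ over $F$. So $I_F$ acts unipotently, hence through a pro-$\ell$ group. In particular $\Lambda$ is tame over $F$.

On $Y_i$, Lemma~\ref{lem:density} shows that $\sW$ and $\Sym^{r-1}V_\ell(\sE_{\lambda_i})$ have the same character on $G_{F_i}$. Since $r\le\ell$, the representation $\Sym^{r-1}\F_\ell^2$ of $SL(2,\F_\ell)$ is absolutely irreducible. By Lemma~\ref{lem:legendre}, 2), the $G_{F_i}$-module $\Sym^{r-1}T_\ell(\sE_{\lambda_i})$ is therefore absolutely irreducible modulo $\ell$. It follows that the two representations are isomorphic, and that their stable lattices are unique up to homothety. Thus
\begin{equation}\label{eq:lattice}
\Lambda|_{F_i}\cong\Sym^{r-1}T_\ell(\sE_{\lambda_i})\otimes_{\Z_\ell}\fo .
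\end{equation}
In particular $\Lambda$ is unramified over $F_i$.

Fix $i$, and form $B$ over $K'$, with $st=\pi'$. The formula $z=i+s^{b_i}$ maps the annulus $|\pi'|<|s|<1$ into $A_i\subset M$. Functions on $M$ are bounded, so we get a homomorphism $\sA\to B$ sending power bounded elements to $B^\circ$. We pull $\Lambda$ back to $\Spec(B)$. In $B$ we have
$$z=i+s^{b_i},\qquad u_i=\epsilon\,t^{-b_i}\quad\text{with }\epsilon=(\pi')^{b_i}/\pi^{a_i}\in\sO_{K'}^\times.$$
So $z$ is a unit in $F_t$ with residue transcendental over $k'$, and the same holds for $u_i$ in $F_s$. This gives embeddings of valued fields $F\subset F_t$ and $F_i\subset F_s$. By continuity they are compatible with the maps from $\sA$. Hence $\Lambda$ is tame over $F_t$ and unramified over $F_s$, and Lemma~\ref{lem:node} gives $\fc(I_{F_t})=\fc(J)$.

The element $\pi'$ is a uniformizer of both $F$ and $F_t$. So $I_{F_t}$ maps onto the tame quotient of $I_F$, and $\fc(I_{F_t})=\fc(I_F)$.

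By \eqref{eq:lattice}, the action of $J$ is computed on the reduction of $\sE_{\lambda_i}$ over $k'((t))$. There $\lambda_i$ has valuation $mb_i$. By Lemma~\ref{lem:legendre}, 1), the reduction is a Tate curve whose parameter has valuation $2mb_i$. So for a suitable basis $e_1,e_2$ of the Tate module, the image of $J$ consists of the maps
$$e_1\mapsto e_1,\qquad e_2\mapsto e_2+\gamma e_1\qquad(\gamma\in 2mb_i\Z_\ell).$$
On $\Sym^{r-1}$ such a map is the identity modulo $\gamma$, and it sends $e_1^{r-2}e_2$ to $e_1^{r-2}e_2+\gamma e_1^{r-1}$. As $2m$ is a unit in $\Z_\ell$, we find $\fc(J)=b_i\fo$.

We conclude that $\fc(I_F)=b_i\fo$ for both $i=0$ and $i=1$. That is, $e\fo=en\fo$, so $n$ is a unit in $\fo$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m=1$. Part 1) is Proposition~\ref{prop:exist}. A sheaf as in part 2), on $X_{K'}$, would restrict to a sheaf on $M_{K'}$ with the same Weil traces. Proposition~\ref{prop:obstruction} excludes this when $\ell\mid n$.
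\end{proof}

\section{Proof of Theorem~\ref{thm:proj}}\label{sec:proj}

We take $m=2$ and replace each puncture of $X_2$ by a handle, leaving $M$ unchanged.

\begin{lemma}\label{lem:cusps}
Let $D$ be one of the seven discs \eqref{eq:discs}. There are a coordinate $\tau$ identifying $D$ with the open unit disc and the puncture with $0$, and integers $\alpha\ge0$, $\beta>0$, such that
$$\sT_\ell|_{D\setminus\{0\}}\cong\sK(\alpha[\pi]+\beta[\tau])\qquad\text{for all }\ell\nmid n.$$
\end{lemma}

\begin{proof}
At $\infty$ we take $\tau=1/z$. Then \eqref{eq:kappa} gives $(\alpha,\beta)=(4n,4n+4)$. For the other discs we use Lemma~\ref{lem:legendre}, 1) and two symmetries. Since $-1$ is a square, the substitution $\xi\mapsto-1-\xi$ gives $\sE_\lambda\cong\sE_{1-\lambda}$. So at $u_i=\pm4$ we take $\tau=(1-\lambda_i)/16$ and $(\alpha,\beta)=(0,2)$. Since $\lambda_i=(4/u_i)^2$ is a square, the substitution $\xi\mapsto\lambda_i\xi$ gives $\sE_{\lambda_i}\cong\sE_{1/\lambda_i}$. So at $u_i=0$ we take $\tau=u_i/16$ and $(\alpha,\beta)=(0,4)$.
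\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
We perform the following operation in each of the seven discs. Put $d=\alpha+\beta$, $\tau_0=\tau/\pi$ and $\tau_1=(\tau-\pi)/\pi$. Let $D'$ be the complement in $D$ of the two closed discs $|\tau_j|\le|\pi|^d$. It contains the disjoint open annuli
$$N_j=\{|\pi|^d<|\tau_j|<1\}\qquad(j=0,1).$$
We replace $D$ by $D'$ and identify $N_0$ with $N_1$ by the equation $\tau_0\tau_1=\pi^d$. The result is a smooth proper geometrically connected analytic curve, which does not depend on $\ell$. Proper analytic curves are projective \cite{FM86}, so it is $X^{\an}$ for a projective curve $X$.

The space $X^{\an}$ contains $M$. We keep the curves $E_x$ for $x\in M$, and put $E_x=\G_m/\pi^{\Z}$ at all other closed points. Part 2) of the conclusion follows from Proposition~\ref{prop:obstruction}.

Now let $\ell\nmid n$. For each disc let $h>1$ be the real quadratic unit defined by
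$$h+h^{-1}=\beta+2.$$
We embed these numbers in $\bar\Q_\ell$, and choose $\fo$ large enough to contain their square roots. On $D'$ consider the class
$$\kappa'=\alpha[\pi]+(h^{-1}-1)[\tau]+(h-1)[\tau-\pi].$$
On the annulus $|\pi|<|\tau|<1$ we have $[\tau-\pi]=[\tau]$, so $\kappa'=\alpha[\pi]+\beta[\tau]$. By Lemma~\ref{lem:cusps} we can glue $\sK(\kappa')$ along this annulus to the restriction of $\sT_\ell\otimes\fo$ to the complement of the discs $|\tau|\le|\pi|$. On the two inner annuli, Lemma~\ref{lem:kummer}, 1) gives
$$\kappa'|_{N_0}=d[\pi]+(h^{-1}-1)[\tau_0],\qquad \kappa'|_{N_1}=d[\pi]+(h-1)[\tau_1].$$
Substituting $[\tau_1]=d[\pi]-[\tau_0]$, we get
$$\kappa'|_{N_1}=hd[\pi]+(1-h)[\tau_0]=h\cdot\kappa'|_{N_0}.$$
As $h$ is a unit and a square, Lemma~\ref{lem:kummer}, 2) identifies the sheaves on $N_0$ and $N_1$ compatibly with their determinants. We obtain a lisse $\fo$-sheaf on $X^{\an}$ with determinant $\fo(1)$. It is algebraic by GAGA, and we let $\sV_\ell$ be the associated $\bar\Q_\ell$-sheaf.

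On $M$ nothing has changed. So the stalks on $M$ are the required ones, and the geometric monodromy is Zariski dense in $SL(2)$, as in Proposition~\ref{prop:exist}. For a closed point of $D'$, the number $\nu(x)$ of Lemma~\ref{lem:kummer}, 3) lies in $\Q(h)$. It equals
\begin{itemize}
\item[] $\alpha+\beta v(\tau)$ if $0<v(\tau)<1$,
\item[] $d-(1-h^{-1})v(\tau_0)$ on $N_0$,
\item[] $d+(h-1)v(\tau_1)$ on $N_1$,
\item[] $d$ elsewhere.
\end{itemize}
Since $0<v(\tau_j)<d$ on $N_j$, it is a positive real number in each case. So the stalk is $V_\ell(E_x)\otimes\bar\Q_\ell$.
\end{proof}

\begin{remark}
The obstruction in Theorem~\ref{thm:main} disappears when one more point is removed. Let $n\ge2$ and $x_0=1-\pi^{n-1}$. In the proof of Proposition~\ref{prop:exist}, with $m=1$, shrink $U_1$ to $\{|z-1|<|\pi|^{n-1}\}$, remove $x_0$ from $\Omega$, and replace $\kappa$ by
$$2\big([\pi]-[z]-[z-1]+[z-x_0]\big).$$
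This class restricts to $\kappa_0$ and $\kappa_1$ on the two overlaps, and its $\nu$ is positive on $\Omega\setminus\{x_0\}$. So for every odd $\ell\ne p$ there is a lisse sheaf on $X\setminus\{x_0\}$ with stalks $V_\ell(E_x)$. Over a finite field, by contrast, a semisimple companion on a dense open subset of a curve is unramified wherever the original sheaf is.
\end{remark}

\begin{remark}
The purity assertion of \cite[Conj.~1.2.10]{Del80} fails over $K$ as well, even in the sense of the monodromy filtration. Take $m=n=1$, remove the point $1/\pi$, and replace $\kappa$ by $\kappa-[1-\pi z]$. The restrictions to the $A_i$ are unchanged. So we again obtain a geometrically irreducible sheaf with determinant $\bar\Q_\ell(1)$, whose stalks on $U_0\cup U_1$ are Tate modules of elliptic curves. At $z=(1-\pi^6)/\pi$ one has $\nu=0$, so the stalk there is $\bar\Q_\ell(1)\oplus\bar\Q_\ell$. It is unramified and has two different weights.
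\end{remark}

\begin{remark}
By Theorem~\ref{thm:main}, the set of odd primes different from $p$ at which companions are missing can be any finite set. We do not know whether a geometrically irreducible sheaf with finite determinant always has companions for all but finitely many $\ell'$. Nor do we know whether counterexamples exist on curves with good reduction.
\end{remark}

\begin{thebibliography}{BLR95}

\bibitem[BL26]{BL26} G. Baldi, Y. H. J. Lam, {\it Murphy's law in non-abelian Hodge theory}, arXiv:2608.02875.

\bibitem[Ber90]{Ber90} V. Berkovich, {\it Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys and Monographs {\bf 33}, Amer. Math. Soc., 1990.

\bibitem[BLR95]{BLR95} S. Bosch, W. L\"utkebohmert, M. Raynaud, {\it Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. {\bf 119} (1995), 361--398.

\bibitem[Del80]{Del80} P. Deligne, {\it La conjecture de Weil II}, Publ. Math. IH\'ES {\bf 52} (1980), 137--252.

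\bibitem[DR73]{DR73} P. Deligne, M. Rapoport, {\it Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. {\bf 349}, Springer, 1973, 143--316.

\bibitem[Dri12]{Dri12} V. Drinfeld, {\it On a conjecture of Deligne}, Moscow Math. J. {\bf 12} (2012), 515--542.

\bibitem[EG18]{EG18} H. Esnault, M. Groechenig, {\it Cohomologically rigid local systems and integrality}, Selecta Math. {\bf 24} (2018), 4279--4292.

\bibitem[FM86]{FM86} J. Fresnel, M. Matignon, {\it Sur les espaces analytiques quasi-compacts de dimension $1$ sur un corps valu\'e complet ultram\'etrique}, Ann. Mat. Pura Appl. {\bf 145} (1986), 159--210.

\bibitem[Har87]{Har87} D. Harbater, {\it Galois coverings of the arithmetic line}, Lecture Notes in Math. {\bf 1240}, Springer, 1987, 165--195.

\bibitem[HZ26]{HZ26} T. Hu, K. Zuo, {\it On the algebraicity of non-abelian Noether--Lefschetz loci of rank-two real local systems}, arXiv:2609.33537.

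\bibitem[Igu59]{Igu59} J. Igusa, {\it Fibre systems of Jacobian varieties III}, Amer. J. Math. {\bf 81} (1959), 453--476.

\bibitem[Laf02]{Laf02} L. Lafforgue, {\it Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. {\bf 147} (2002), 1--241.

\bibitem[LZ19]{LZ19} Q. Lu, W. Zheng, {\it Compatible systems and ramification}, Compos. Math. {\bf 155} (2019), 2334--2353.

\bibitem[Pet23]{Pet23} A. Petrov, {\it Geometrically irreducible $p$-adic local systems are de Rham up to a twist}, Duke Math. J. {\bf 172} (2023), 963--994.

\bibitem[SGA1]{SGA1} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem[Vid04]{Vid04} I. Vidal, {\it Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. {\bf 13} (2004), 349--391.

\bibitem[Zhe09]{Zhe09} W. Zheng, {\it Sur l'ind\'ependance de $l$ en cohomologie $l$-adique sur les corps locaux}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 291--334.

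\end{thebibliography}

\end{document}
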